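\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}
\usepackage[colorlinks,linkcolor=red,citecolor=blue]{hyperref}

\newtheorem{claim}{Claim}[section]
\newtheorem{conj}[claim]{Conjecture}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[claim]{Proposition}
\newtheorem{cor}[claim]{Corollary}
\newtheorem{lem}[claim]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[claim]{Definition}
\newtheorem{rem}[claim]{Remark}
\numberwithin{equation}{section}

\newcommand{\case}[1]{\vspace{0.3cm}\noindent\framebox{#1.}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qb}{{\overline{\Q}}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Int}{{\mathcal I}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\fp}{{\mathfrak p}}
\newcommand{\Nm}{{\mathrm N}}
\newcommand{\lcm}{{\mathrm{lcm}}}
\newcommand{\disc}{{\mathrm{disc}}}

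\title{The least common multiple of a polynomial sequence and its radical outside a sparse set of scales}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\Z[x]$ be irreducible of degree $d\ge3$, let $L_f(N)=\lcm(f(1),\ldots,f(N))$ and let $\ell_f(N)$ be its radical. A conjecture of Cilleruelo predicts that $\log L_f(N)\sim(d-1)N\log N$. We prove that for every $\epsilon>0$ the integers $N\le X$ with
$$|\log L_f(N)-(d-1)N\log N|>\epsilon N\log N$$
lie in only $O(\log\log X)$ dyadic intervals.

With exceptions of the same kind we prove that $\log\ell_f(N)\ge(c_d-\epsilon)N\log N$, where $c_d\ge7/6$, $c_d\to\infty$, and $c_3=2$ is optimal. Entin's constant, valid for all large $N$, is asymptotic to $\frac{32}{15d}$. In that setting we obtain a constant asymptotic to $\frac{\log d}{d\log\log d}$.
\end{abstract}

\maketitle

\section{Introduction}

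For $f\in\Z[x]$ with no positive integer roots write
$$L_f(N)=\lcm(f(1),\ldots,f(N)),\qquad \ell_f(N)=\prod_{p\mid L_f(N)}p.$$
When $f(x)=x$, the asymptotic $\log L_f(N)\sim N$ is Chebyshev's form of the prime number theorem. Irreducible polynomials of higher degree give faster growth. Cilleruelo \cite{Cil11} determined it for quadratics and proposed the general answer.

\begin{conj}\label{conj:C}
If $f\in\Z[x]$ is irreducible of degree $d\ge2$, then
\begin{equation}\label{eq:conj}\log L_f(N)\sim(d-1)N\log N.\end{equation}
\end{conj}

Sah \cite{Sah20} proposed a stronger form, which he proved for $d=2$.

\begin{conj}\label{conj:S}
Under the same hypothesis, $\log\ell_f(N)\sim(d-1)N\log N$.
\end{conj}

\noindent{\bf Convention.} Irreducibility is over $\Q$, the leading coefficient of $f$ is $f_d$, and $p$ denotes a prime. We write $A\gtrsim B$ if $A\ge(1-o(1))B$ as $N\to\infty$ with $f$ fixed. A \emph{dyadic interval} is an interval $[Y,2Y]$ with $Y\ge1$.
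\medskip

The upper bound
\begin{equation}\label{eq:upper}\log L_f(N)\lesssim(d-1)N\log N\end{equation}
holds in every degree \cite{Cil11,MR21}, so both conjectures ask for a lower bound. Maynard and Rudnick \cite{MR21} established the order of magnitude $N\log N$. Sah \cite{Sah20} obtained the constant $1$ for $L_f$ and the constant $2/d$ for $\ell_f$. For $d\ge3$, Entin \cite[Theorem 1]{Ent24} sharpened the second bound to
\begin{equation}\label{eq:entin}
\log\ell_f(N)\gtrsim\frac{d-1}{V_d}N\log N,\qquad V_d=\sum_{k=1}^{k_d}(d-k),\qquad k_d=\min(d-2,\lfloor3d/4\rfloor).
\end{equation}
This constant is at most $1$ and is asymptotic to $\frac{32}{15d}$. For special $f$ he obtained larger constants for $\ell_f$, and constants between $1$ and $2$ for $L_f$. Technau \cite{Tec24} independently treated even polynomials. Rudnick and Zehavi \cite{RZ21} proved a version of \eqref{eq:conj} for almost all shifts of a polynomial, in a range of shifts growing with $N$.

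We show that every irreducible polynomial satisfies \eqref{eq:conj}, to any given accuracy, at all but very few scales.

\begin{defi}
A set $\cE\subset\N$ is \emph{sparse} if there is a constant $C$ such that, for every $X\ge2$, the set $\cE\cap[X,X^2]$ can be covered by $C$ dyadic intervals.
\end{defi}

It takes about $\log_2X$ dyadic intervals to cover $[1,X]$, whereas the elements of a sparse set up to $X$ are covered by $O(\log\log X)$ of them. Our main result is the following.

\begin{thm}\label{thm:L}
Let $f\in\Z[x]$ be irreducible of degree $d\ge3$ and let $\epsilon>0$. Then
\begin{equation}\label{eq:main}|\log L_f(N)-(d-1)N\log N|\le\epsilon N\log N\end{equation}
for all $N$ outside a sparse set. In particular, the $N\le X$ for which \eqref{eq:main} fails lie in $O_{f,\epsilon}(\log\log X)$ dyadic intervals.
\end{thm}

\begin{cor}\label{cor:L}
Let $f$ be as in Theorem \ref{thm:L}.
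\begin{enumerate}
\item[(i)] For any function $\psi(X)\to\infty$, the asymptotic \eqref{eq:conj} holds as $N\to\infty$ outside a set $\cE$ which satisfies $\sum_{N\in\cE,\,N\le X}1/N\le\psi(X)\log\log X$ for large $X$.
\item[(ii)] Let $N_j$ be positive integers with $N_{j+1}\ge2N_j$ and $\log\log N_j=o(j)$, for example $N_j=j!$ or $N_j=2^{j^{100}}$. Then \eqref{eq:conj} holds for $N=N_j$ as $j\to\infty$ in a set of density one.
\end{enumerate}
\end{cor}

\begin{proof}
Let $\cE_k$ be the set where \eqref{eq:main} fails for $\epsilon=1/k$. These sets increase with $k$. Put $\cE=\bigcup_k(\cE_k\cap[X_k,\infty))$. The sum of reciprocals of $\cE_k\cap[1,X]$ is $O_k(\log\log X)$, so (i) holds if $X_k$ grows fast enough. In (ii) a dyadic interval contains at most two terms. Hence $\cE_k$ contains $O_k(\log\log N_J)=o(J)$ of the first $J$ terms, and the same construction applies.
\end{proof}

We turn to the radical. Let $R_d$ be the largest integer $R\ge1$ with $(10^4R)^R\le d$, and put $R_d=1$ if there is none. Thus $R_d\sim\log d/\log\log d$ as $d\to\infty$.

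\begin{thm}\label{thm:l}
Let $f\in\Z[x]$ be irreducible of degree $d\ge3$ and let $\epsilon>0$. For all $N$ outside a sparse set,
$$\log\ell_f(N)\ge(c_d-\epsilon)N\log N,\qquad c_d=\max\left(\frac{d-1}{k_d},\ R_d-1\right).$$
\end{thm}

\begin{rem}
We have $c_d\ge7/6$ in every degree and $c_d\to\infty$, while the constant in \eqref{eq:entin} tends to $0$. Since $c_3=2$, for cubics we get Conjecture \ref{conj:S} in the sense of Theorem \ref{thm:L}. The recent preprint \cite{OAI26} shows that for $4\le d\le8$ only $O_f(X^{1-\delta})$ integers $n\in(X,2X]$ have $p^{d-2}\mid f(n)$ for some $p>X$, with $\delta=\delta(f)>0$. Using this in place of Proposition \ref{prop:free} replaces $k_d$ by $d-3$ in these degrees, and gives the optimal constant $3$ for quartics. Our theorems do not depend on that preprint.
\end{rem}

Our last result has no exceptional set. It improves \eqref{eq:entin} by a factor which tends to infinity with $d$, though the gain appears only for very large $d$.

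\begin{thm}\label{thm:all}
Let $f\in\Z[x]$ be irreducible of degree $d\ge3$. Then
$$\log\ell_f(N)\gtrsim\frac{R_d-1}{d}N\log N.$$
\end{thm}

\begin{rem}
We do not prove that the exceptional sets in Theorem \ref{thm:L} are finite, so Conjecture \ref{conj:C} itself is not settled here. Our argument compares scales only when their logarithms are nearly equal. The resulting bound has the same shape as Mumford's bound \cite{Mum65} for rational points on curves.
\end{rem}

Section \ref{sec:strategy} describes the method and its sources. Section \ref{sec:nonvanishing} proves the main technical tool, and the last two sections prove the theorems.

\section{General strategy}\label{sec:strategy}

As in \cite{Cil11,MR21,Sah20,Ent24}, the primes $p\le N$ cause no difficulty. By \cite[Proposition 2.1]{Sah20} and $\sum_{n\le N}\log|f(n)|\sim dN\log N$,
\begin{equation}\label{eq:small}
\sum_{n\le N}\sum_{p\le N}v_p(f(n))\log p\sim N\log N,\qquad
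\sum_{n\le N}\sum_{p>N}v_p(f(n))\log p\sim(d-1)N\log N.
\end{equation}
Let $r_p(N)$ be the number of $1\le n\le N$ with $p\mid f(n)$, and put
$$E_f(N)=\sum_{\substack{p>N\\ r_p(N)\ge2}}\log p,\qquad \Lambda_f(N)=\sum_{p>N}r_p(N)\log p.$$

\begin{lem}\label{lem:reduction}
Let $f$ be irreducible of degree $d\ge3$. For large $N$,
\begin{align}
\log L_f(N)&\ge(d-1-o(1))N\log N-d^2E_f(N),\label{eq:redL}\\
\log\ell_f(N)&\ge\max\big(\Lambda_f(N)-dE_f(N),\ \Lambda_f(N)/d\big).\label{eq:redl}
\end{align}
\end{lem}

\begin{proof}
If $p>N$ and $N$ is large, then $r_p(N)\le d$, and $v_p(f(n))\le d$ for all $n\le N$. A prime with $r_p(N)=1$ contributes the same amount to $\log L_f(N)$ as to the second sum in \eqref{eq:small}. A prime with $r_p(N)\ge2$ contributes at most $d^2\log p$ to that sum. This gives \eqref{eq:redL}. Both bounds in \eqref{eq:redl} follow from $r_p(N)\le d$.
\end{proof}

Theorem \ref{thm:L} therefore comes down to the following statement.

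\begin{prop}\label{prop:E}
Let $f$ be irreducible of degree $d\ge3$ and let $\epsilon>0$. The set of $N$ with $E_f(N)>\epsilon N\log N$ is sparse.
\end{prop}

If $p$ is counted by $E_f(N)$, then some pair $\theta=(\alpha,\beta)$ of distinct roots of $f$ is congruent, modulo a prime above $p$, to a point of $\{1,\ldots,N\}^2$. Take $t$ scales $N_1<\cdots<N_t$ and a parameter $k$ of the size of $N_t$. Counting dimensions gives a polynomial $G\in\Z[x,y]$ of degree $O(k\sqrt t)$ which vanishes to order $k/N_i$ on $\{1,\ldots,N_i\}^2$ for each $i$. If all $t$ scales are exceptional, the primes in question contribute $\gg\epsilon tk\log N_t$ to the logarithm of the norm of $G(\theta)$. With suitable control of the coefficients this logarithm is $O(\sqrt t\,k\log N_t)$. For large $t$ this is a contradiction, provided that $G(\theta)\ne0$.

The difficulty is to secure $G(\theta)\ne0$. We give each scale its own pair of variables and ask for small degree only in the diagonal direction, as in the method of Vojta \cite{Voj91} and Faltings \cite{Fal91}. That method has recently been applied to greatest common divisors on abelian surfaces \cite{GCD26}. We then prove an analogue of Roth's lemma for integer-valued polynomials (Proposition \ref{prop:roth}). Although $\theta$ has bounded height, the binomial coefficients $\binom{\alpha+u}{M}$ with $u\in\Z$ have height $\gg M\log M$, and this is what the lemma uses. Its proof combines the scheme of Faltings' product theorem with translations, as in Philippon's zero estimate \cite{Phi86}. The use of binomial coefficients in auxiliary polynomials goes back to Fel'dman; see \cite{Wal00}.

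For the radical we also need a lower bound on $\Lambda_f(N)$. One is proved in Section \ref{sec:radical}. Another comes from the following consequence of the work of Hooley \cite{Hoo67} and Browning \cite{Bro11}, recorded in \cite[Proposition 2.2]{Ent24}.

\begin{prop}\label{prop:free}
Let $f$ be irreducible of degree $d\ge3$. Only $o(N)$ integers $1\le n\le N$ satisfy $v_p(f(n))>k_d$ for some $p>N$.
\end{prop}

\section{A non-vanishing result for integer-valued polynomials}\label{sec:nonvanishing}

In this section $x=(x_1,\ldots,x_n)$, $M\ge2$ is an integer, and implied constants depend only on $n$ unless stated otherwise. Degree means total degree, and $h$ is the absolute logarithmic Weil height.

Let $\Int\subset\Q[x]$ be the ring of polynomials which take integer values on $\Z^n$. The polynomials $\binom xa=\prod_j\binom{x_j}{a_j}$, $a\in\Z_{\ge0}^n$, form a $\Z$-basis of $\Int$. The coefficient of $\binom xa$ in $P$ is $\Delta^aP(0)$, where $\Delta_j$ is the forward difference in $x_j$. We write $|a|=\sum_j a_j$ and
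$$\|P\|=\max\{|P(x)|:\ x\in\C^n,\ |x_j|\le M\text{ for all }j\}.$$
This norm is submultiplicative, and $\|\binom xa\|\le2^{nM+|a|}$. By the maximum principle,
\begin{equation}\label{eq:growth}
|P(x)|\le\rho^{\deg P}\|P\|\qquad\text{if }\rho\ge1\text{ and }|x_j|\le\rho M\text{ for all }j.
\end{equation}
Consequently, if $\deg P\le(n+1)M$, the sum of the absolute values of the coefficients of $P$ in the basis $\binom xa$ agrees with $\|P\|$ up to a factor $e^{O(M)}$.

\begin{lem}\label{lem:der}
For an integer $\nu\ge1$ put $\Omega_\nu=\prod_{j\le\min(\nu,M)}\lcm(1,\ldots,\lfloor M/j\rfloor)$. Let $P\in\Int$ have degree at most $M$, let $|a|\le\nu$, and let $u\in\Z^n$ satisfy $|u_j|\le M$. Then $\Omega_\nu\,(\partial^aP)(x+u)$ lies in $\Int$ and has norm at most $e^{O(M\log2\nu)}\|P\|$.
\end{lem}

\begin{proof}
On polynomials, $\partial_j=\sum_{i\ge1}(-1)^{i-1}\Delta_j^i/i$. Hence $\partial^aP$ is a sum of at most $2^M$ terms $\pm\Delta^bP/(i_1\cdots i_{|a|})$ with $i_1+\cdots+i_{|a|}=|b|\le M$. The $j$-th largest of $i_1,\ldots,i_{|a|}$ is at most $M/j$, so their product divides $\Omega_\nu$. By \eqref{eq:growth}, $\|(\Delta^bP)(x+u)\|\le6^M\|P\|$. Finally, Chebyshev's bound gives $\log\Omega_\nu\ll\sum_{j\le\nu}M/j\ll M\log2\nu$.
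\end{proof}

\begin{lem}\label{lem:height}
Let $\gamma\in\Qb\setminus\Q$. If $M\ge M_0(\gamma)$, then $h\big(\binom{\gamma+u}M\big)\ge\frac13M\log M$ for every $u\in\Z$.
\end{lem}

\begin{proof}
Let $F=\Q(\gamma)$ have degree $e\ge2$, and let $\rho(p)$ be the number of prime ideals of $F$ of norm $p$. All but finitely many $p$ are unramified in $F$ and have the property that $\gamma$ is integral at each $\fp\mid p$ and generates its residue field. If such a $\fp$ has residue degree greater than $1$, every element of $\gamma+\Z$ is a $\fp$-adic unit. Then $\binom{\gamma+u}M$ has valuation $-v_p(M!)$ at $\fp$. Therefore
$$e\,h\left(\binom{\gamma+u}M\right)\ge\sum_{p\le M}(e-\rho(p))v_p(M!)\log p-O_\gamma(M)=(e-1)M\log M+O_\gamma(M).$$
Here we used $v_p(M!)=M/p+O(1+M/p^2)$ and Mertens' theorem for $\Q$ and for $F$, the latter in the form $\sum_{p\le M}\rho(p)(\log p)/p=\log M+O_F(1)$.
\end{proof}

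Next we need an arithmetic B\'ezout inequality for $\Int$. Let $e_1,\ldots,e_n$ be the standard basis of $\C^n$, and let $\C^J$ be the span of the $e_j$ with $j\in J$.

\begin{defi}
Let $Y\subset\C^n$ be an irreducible variety. A set $J\subset\{1,\ldots,n\}$ is \emph{transversal} to $Y$ if $\C^J$ is a complement to the tangent space of $Y$ at a general point.
\end{defi}

Transversal sets exist, and their size is the codimension of $Y$.

\begin{lem}\label{lem:bezout}
Let $\cP\subset\Int$ be a finite set of polynomials of degree at most $M$. Let $Y_1,\ldots,Y_r$ be distinct irreducible components of its zero set, all of codimension $c\ge1$, and let $J$ be transversal to each of them. Let $m_j$ $(j\in J)$ be positive integers, with product $m$. Suppose that $\partial^aP$ vanishes on every $Y_i$ whenever $P\in\cP$, $a$ is supported on $J$, and $a_j<m_j$ for $j\in J$.
\begin{enumerate}
\item[(i)] We have $rm\le M^c$.
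\item[(ii)] Suppose that $g\in\Int$ has degree at most $M$ and takes a constant value $\gamma_i\in\Qb$ on each $Y_i$. If $H\ge1$ and $\|g\|+\sum_{P\in\cP}\|P\|\le H$, then
$$m\sum_{i=1}^rh(\gamma_i)\ll M^c(\log H+M).$$
\end{enumerate}
\end{lem}

\begin{proof}
{\bf (i).} Let $G_1,\ldots,G_c$ be linear combinations of the elements of $\cP$, and let $G_{c+1},\ldots,G_n$ be linear combinations of the $\binom xa$ with $|a|\le M$. Write $\mathbf c$ for the vector of all the coefficients.

Choose $G_1,\ldots,G_c$ general. Away from the zero set of $\cP$ their common zeros have codimension at least $c$, so each $Y_i$ is a component of $\{G_1=\cdots=G_c=0\}$. Then choose $G_{c+1},\ldots,G_n$ general. By Bertini's theorem they cut $Y_i$ transversally in $M^{n-c}\deg Y_i$ points, which avoid any prescribed proper closed subset of $Y_i$. We may thus assume that each such point $y$ is a smooth point of $Y_i$, that $\C^J$ is a complement to the tangent space at $y$, and that $y$ lies on no other component of $\{G_1=\cdots=G_c=0\}$. Call these choices of $\mathbf c$ admissible. They form a Zariski dense set.

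Each such $y$ is an isolated common zero of $G_1,\ldots,G_n$. Near $y$, the variety $Y_i$ is given by equations $\xi_j=0$ $(j\in J)$, where $\xi_j-x_j$ is a holomorphic function of the variables outside $J$. Taylor's formula in the variables of $J$ shows that $\cP$ lies in the ideal $(\xi_j^{m_j}:j\in J)$ of the ring $\mathcal O_y$ of holomorphic germs at $y$. The $\xi_j$ together with $G_{c+1},\ldots,G_n$ are local coordinates at $y$. Hence the multiplicity $\dim\mathcal O_y/(G_1,\ldots,G_n)$ is at least $m$. B\'ezout's bound for isolated zeros gives $rmM^{n-c}\le M^n$.

{\bf (ii).} We use a perturbed Macaulay determinant, as in Canny \cite{Can90}, written in the binomial basis. Let $V$ be the space of polynomials of degree at most $(n+1)M$. Write $V=V_0\oplus V_1$, where $V_0$ is spanned by the $\binom xa$ with all $a_j<M$ and $V_1$ by the other $\binom xa$ in $V$. With two more parameters $\lambda,\tau$, put $G_j^\tau=G_j+\tau\binom{x_j}M$ and define $\Phi:V\to V$ by
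$$\Phi\binom xa=\begin{cases}(\lambda-g)\binom xa&\text{if all }a_j<M,\\[2pt]
G_j^\tau\binom x{a-Me_j}&\text{if $j$ is the first index with }a_j\ge M.\end{cases}$$
Since $\Int$ is a ring, $D=\det\Phi$ lies in $\Z[\lambda,\tau,\mathbf c]$. In each column of the matrix of $\Phi$, the absolute values of all the integer coefficients sum to at most $He^{O(M)}$. As $\dim V\ll M^n$, the absolute values of the coefficients of $D$ sum to at most
\begin{equation}\label{eq:Dsize}\exp\big(O(M^n(\log H+M))\big).\end{equation}

Let $D_1(\tau,\mathbf c)$ be the determinant of the map $V_1\to V/V_0\cong V_1$ induced by $\Phi$. The product $\binom{x_j}M\binom x{a-Me_j}$ is a nonzero multiple of $\binom xa$ plus terms of lower degree. So the leading coefficient of $D_1$ in $\tau$ is a nonzero constant.

Fix an admissible $\mathbf c$ and a small $\tau\ne0$, so that $D_1\ne0$. Then $V=V_0\oplus\Phi(V_1)$. Let $\Gamma:V_0\to V_0$ be multiplication by $g$ followed by projection along $\Phi(V_1)$. Then
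$$D=D_1\det(\lambda-\Gamma),$$
and in particular $D\neq0$. Put $A_\tau=\C[x]/(G_1^\tau,\ldots,G_n^\tau)$. The space $\Phi(V_1)$ maps to zero in $A_\tau$, so $V$ and $V_0$ have the same image there. This image contains $1$ and is stable under multiplication by each $x_j$, so it is all of $A_\tau$. Moreover $\Gamma$ lifts multiplication by $g$ on $A_\tau$. Hence $D$ is divisible by the characteristic polynomial of that multiplication. This polynomial is $\prod_y(\lambda-g(y))$, where $y$ runs over the common zeros of the $G_j^\tau$ with multiplicity.

Write $D=\tau^l(D_0+\tau D')$ with $0\ne D_0\in\Z[\lambda,\mathbf c]$ and $D'\in\Z[\lambda,\tau,\mathbf c]$. As $\tau\to0$, an isolated common zero of the $G_j$ of multiplicity $m'$ is the limit of $m'$ common zeros of the $G_j^\tau$, counted with multiplicity. By the proof of (i), it follows that $D_0(\lambda,\mathbf c)$ is divisible by
$$\Pi(\lambda)=\prod_{i=1}^r(\lambda-\gamma_i)^{mM^{n-c}}$$
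for every admissible $\mathbf c$. Now $\Pi$ does not depend on $\mathbf c$, and the admissible $\mathbf c$ are dense. So $\Pi$ divides every coefficient of $D_0$ as a polynomial in $\mathbf c$. Choose a nonzero coefficient $D_{00}\in\Z[\lambda]$. The sum of the heights of its roots, with multiplicity, is at most the logarithm of its Mahler measure, and the Mahler measure is at most \eqref{eq:Dsize}. Thus $mM^{n-c}\sum_ih(\gamma_i)\ll M^n(\log H+M)$.
\end{proof}

Now let $n=2t$ and group the variables into blocks $z_i=(x_{2i-1},x_{2i})$, $1\le i\le t$. The variable $x_j$ belongs to block $\bar\jmath=\lceil j/2\rceil$. Call $\theta=(\alpha,\beta)\in\Qb^2$ \emph{independent} if $1,\alpha,\beta$ are linearly independent over $\Q$, and write $\Theta=(\theta,\ldots,\theta)\in\C^n$.

\begin{prop}\label{prop:roth}
For $t\ge1$ and $0<\sigma\le1$ there are $W\ge2$ and $0<\eta\le1$ with the following property. Let $\theta$ be independent and let $M\ge M_0(t,\sigma,\theta)$. Let $U_i,\nu_i$ $(1\le i\le t)$ be positive integers with
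$$U_1\ge W,\qquad U_{i+1}\ge WU_i,\qquad nU_t\le M,\qquad U_i\nu_i\ge\sigma M,\qquad\nu_i\le M^\eta.$$
Let $P\in\Int$ be nonzero, with $\deg P\le M$ and $\log\|P\|\le\eta M\log M$. Then
$$(\partial^aP)(\Theta+u)\ne0$$
for some $a,u\in\Z^n$ with $0\le a_j\le n\nu_{\bar\jmath}$ and $0\le u_j\le nU_{\bar\jmath}$ for all $j$.
\end{prop}

\begin{proof}
Put $B=\lceil\sigma^{-n}\rceil$ and $W=2B^2+1$, and suppose that the conclusion fails. Let $\Omega=\Omega_\nu$ with $\nu=n^2\max_i\nu_i$. For $0\le l\le n$ put
$$\Sigma_l=\{u\in\Z^n:0\le u_j\le lU_{\bar\jmath}\},\qquad
\cP_l=\{\Omega\,(\partial^aP)(x+u):\ u\in\Sigma_l,\ 0\le a_j\le l\nu_{\bar\jmath}\}.$$
By Lemma \ref{lem:der}, $\cP_l\subset\Int$. Let $Z_l$ be the zero set of $\cP_l$. Then $\C^n\ne Z_0\supset Z_1\supset\cdots\supset Z_n\ni\Theta$.

\case{Step 1} \emph{A component with few translates.} Let $d_l$ be the largest dimension of a component of $Z_l$ which meets $\Theta+\Sigma_{n-l}$. We have $n-1\ge d_0\ge\cdots\ge d_n\ge0$, so $d_l=d_{l+1}$ for some $l<n$. Let $Y$ be a component of $Z_{l+1}$ of this dimension which meets $\Theta+\Sigma_{n-l-1}$, and let $c\ge1$ be its codimension.

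Put $\Sigma=\{u\in\Z^n:0\le u_j<U_{\bar\jmath}\}$. For $u\in\Sigma$, the translate $Y+u$ lies in $Z_l$, meets $\Theta+\Sigma_{n-l}$ and has dimension $d_l$. It is therefore a component of $Z_l$. Also, the derivative $\partial^a$ of any element of $\cP_l$ vanishes on $Y+u$ if all $a_j<\nu_{\bar\jmath}$.

The stabilizer $T=\{v\in\C^n:Y+v=Y\}$ is a Zariski closed subgroup, hence a linear subspace. It lies in every tangent space of $Y$. The number $r$ of distinct translates $Y+u$, $u\in\Sigma$, is the number of classes of $\Sigma$ modulo $T$.

Choose $J$ transversal to $Y$ with $U_J=\prod_{j\in J}U_{\bar\jmath}$ as small as possible, and put $m=\prod_{j\in J}\nu_{\bar\jmath}$. Then $mU_J\ge M^c/B$. Since $T\cap\C^J=0$, the $U_J$ elements of $\Sigma_J=\Sigma\cap\C^J$ are distinct modulo $T$. Together with Lemma \ref{lem:bezout}(i), applied to $\cP_l$ and the translates of $Y$, this gives
\begin{equation}\label{eq:r}
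U_J\le r\le M^c/m\le BU_J,\qquad rm\ge M^c/B.
\end{equation}

\case{Step 2} \emph{A small linear form in one block is constant on $Y$.} Let $k\notin J$. The sets
\begin{equation}\label{eq:slices}\Sigma_J+qe_k\qquad(q\in\Z,\ 0\le q<U_{\bar k})\end{equation}
lie in $\Sigma$, and each has $U_J$ classes modulo $T$. By \eqref{eq:r}, no $B+1$ of them are pairwise disjoint modulo $T$. Applying this to $q=0,\ldots,B$, we find in $T$ a vector
$$e_k-\sum_{j\in J}b_{jk}e_j$$
whose coefficients $b_{jk}$ are rational with denominators at most $B$. These $n-c$ vectors are linearly independent. Hence they span $T$, and $Y$ is a coset of $T$. For each $j\in J$ the form
$$\omega_j(x)=x_j+\sum_{k\notin J}b_{jk}x_k$$
vanishes on $T$. On the set \eqref{eq:slices} its values lie in $qb_{jk}+[0,U_{\bar\jmath})$. Considering $q=0,q_0,\ldots,Bq_0$, we see that there is no positive integer $q_0$ with
\begin{equation}\label{eq:q0}Bq_0<U_{\bar k}\qquad\text{and}\qquad q_0|b_{jk}|\ge U_{\bar\jmath}.\end{equation}

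Suppose that $b_{jk}\ne0$, so that $|b_{jk}|\ge1/B$. Then $(J\setminus\{j\})\cup\{k\}$ is also transversal to $Y$, and the minimality of $U_J$ gives $\bar k\ge\bar\jmath$. If $\bar k>\bar\jmath$, then $q_0=BU_{\bar\jmath}$ satisfies \eqref{eq:q0}, because $W>B^2$. Hence $\bar k=\bar\jmath$. If $|b_{jk}|>2B$, then $q_0=\lceil U_{\bar\jmath}/(2B)\rceil$ satisfies \eqref{eq:q0}, because $U_{\bar\jmath}>2B$. Hence $|b_{jk}|\le2B$.

Clearing the denominator of any one $\omega_j$, we obtain a nonzero form
$$\omega(x)=b_1x_{2i-1}+b_2x_{2i},\qquad b_1,b_2\in\Z,\quad|b_1|,|b_2|\le2B^2,$$
which is constant on $Y$.

\case{Step 3} \emph{Comparison of heights.} Put $g=\binom{\omega(x)}M\in\Int$, so that $\log\|g\|\ll B^2M$. Each $Y+u$, $u\in\Sigma$, meets $\Theta+\Z^n$. So the value of $\omega$ on it lies in $b_1\alpha+b_2\beta+\Z$. The number $b_1\alpha+b_2\beta$ is irrational and belongs to a finite set depending only on $B$ and $\theta$. By Lemma \ref{lem:height}, the value of $g$ on each $Y+u$ has height at least $\frac13M\log M$.

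The set $\cP_l$ has $M^{O(1)}$ elements. By Lemma \ref{lem:der} we may apply Lemma \ref{lem:bezout}(ii) with $\log H\ll\eta M\log M+B^2M$. Using $rm\ge M^c/B$ we get
$$\frac{M\log M}{3B}\ll\eta M\log M+B^2M,$$
with an implied constant depending only on $t$. This is false if $\eta$ is small in terms of $t,\sigma$ and $M$ is large.
\end{proof}

\section{Proof of Theorem \ref{thm:L}}

We first construct the polynomial $G$ described in Section \ref{sec:strategy}. We then use it to bound $E_f$ on average over $t$ scales.

\begin{lem}\label{lem:aux}
For each $t\ge2$ there are $W_1\ge2$ and $0<\eta_1\le1$ with the following property. Let $\theta$ be independent, and let $N_1,\ldots,N_t$ be integers with $N_1\ge N_0(t,\theta)$ and
\begin{equation}\label{eq:scales}
N_{i+1}\ge W_1N_i\quad(1\le i<t),\qquad N_t\le N_1^{1+\eta_1}.
\end{equation}
Put $k=4tN_t$ and $K=\lceil20\sqrt t\,\rceil k$. Then there is $G\in\Z[x,y]$ of degree at most $K$ such that:
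\begin{enumerate}
\item[(a)] $G(\theta)\ne0$;
\item[(b)] $\log|G(\theta')|\le2K\log N_t$ for every Galois conjugate $\theta'$ of $\theta$;
\item[(c)] for each $i$, $G$ vanishes to order at least $k/N_i$ at every point of $\{1,\ldots,N_i\}^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We use the notation of Section \ref{sec:nonvanishing}, with implied constants depending only on $t$. Set
$$n=2t,\qquad M=2nK,\qquad\nu_i=\lceil N_t/N_i\rceil,\qquad\mu_i=2n\nu_i,\qquad U_i=\lfloor N_i/n\rfloor.$$
Then $k\le N_i\mu_i\le2k$, $M\asymp N_t$, and $\nu_i\le2N_1^{\eta_1}$. Let $\Omega=\Omega_\nu$ with $\nu=n^2\nu_1$. Note that $\nu\ge2\mu_i$ for all $i$ and that $M\log2\nu\ll\eta_1M\log M+M$.

Write $w=(z_2-z_1,\ldots,z_t-z_1)$, a vector of $n-2$ linear forms. We look for a polynomial
$$P=\sum_{|a|\le K}\ \sum_{|b|\le M-K}c_{ab}\binom{z_1}a\binom wb,\qquad c_{ab}\in\Z,$$
which vanishes to order at least $2\mu_i$ along the subspace $\{z_i=s\}$, for each $i$ and each $s\in\{1,\ldots,2N_i\}^2$. Put $S=\binom{M+n-2}{n-2}$. The number of unknowns is
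$$\binom{K+2}2\binom{M-K+n-2}{n-2}\ge\frac{K^2}2\left(1-\frac KM\right)^{n-2}S\ge\frac{K^2S}4\ge100tk^2S.$$

Each derivative of $P$ with respect to $z_i$, restricted to $z_i=s$, is a polynomial of degree at most $M$ in $n-2$ variables. It is zero if it vanishes at the $S$ points of $\Z_{\ge0}^{n-2}$ with coordinate sum at most $M$. So the number of linear equations to be imposed is
$$\sum_{i=1}^t4N_i^2\binom{2\mu_i+1}2S\le12S\sum_{i=1}^tN_i^2\mu_i^2\le48tk^2S.$$
Each $\binom{z_1}a\binom wb$ lies in $\Int$ and has norm $e^{O(M)}$. By Lemma \ref{lem:der}, the equations multiplied by $\Omega$ have integer coefficients of size $e^{O(M\log2\nu)}$. There are at least twice as many unknowns as equations. Siegel's lemma therefore gives a nonzero solution $P\in\Int$ with
\begin{equation}\label{eq:Psize}\log\|P\|\le O(\eta_1M\log M+M).\end{equation}

For large $N_1$ we have $U_i\ge N_i/(2n)$, so $U_i\nu_i\ge N_t/(2n)\ge\sigma M$ for some $\sigma=\sigma(t)\in(0,1]$. Let $W,\eta$ be given by Proposition \ref{prop:roth}. Take $W_1=2W$ and take $\eta_1$ small in terms of $t$. All the hypotheses of that proposition then hold for large $N_1$. We obtain vectors $a=(a^{(1)},\ldots,a^{(t)})$ and $u=(u^{(1)},\ldots,u^{(t)})$, written in blocks, with
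$$(\partial^aP)(\Theta+u)\ne0,\qquad|a^{(i)}|\le\mu_i,\qquad u^{(i)}\in\{0,\ldots,N_i\}^2.$$
In particular $|a|\le t\mu_1=\nu$. For $z=(x,y)$ define
$$G(z)=K!\,\Omega\,(\partial^aP)(z+u^{(1)},\ldots,z+u^{(t)}).$$
Property (a) is immediate.

In the coordinates $(z_1,w)$ the polynomial $P$ has degree at most $K$ in $z_1$, and the same is true of $\partial^aP$. Our substitution makes $w$ constant, so $\deg G\le K$. By Lemma \ref{lem:der}, $G/K!$ is integer-valued. Hence $G\in\Z[x,y]$.

For large $N_1$ the coordinates of each $\theta'$ have absolute value at most $M$. By Lemma \ref{lem:der} and \eqref{eq:Psize},
$$\log|G(\theta')|\le K\log K+O(\eta_1M\log M+M).$$
As $M=2nK\asymp N_t$, this gives (b) when $\eta_1$ is small and $N_1$ is large.

Finally let $s\in\{1,\ldots,N_i\}^2$. Then $P$ vanishes to order at least $2\mu_i$ along $z_i=s+u^{(i)}$. Derivatives in the other blocks do not lower this order, and those in block $i$ lower it by at most $\mu_i$. So $G$ vanishes at $s$ to order at least $\mu_i\ge k/N_i$.
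\end{proof}

\begin{lem}\label{lem:average}
Let $f$ be irreducible of degree $d\ge3$ and let $t\ge2$. If $N_1,\ldots,N_t$ satisfy \eqref{eq:scales} and $N_1\ge N_0(t,f)$, then
$$\sum_{i=1}^t\frac{E_f(N_i)}{N_i\log N_i}\le210\,d^2\sqrt t.$$
\end{lem}

\begin{proof}
Let $F$ be the splitting field of $f$. For an ordered pair $\theta=(\alpha,\beta)$ of distinct roots, let $\mathcal S_\theta(N)$ be the set of prime ideals $\fp\nmid f_d$ of $F$ such that $\theta\equiv s\pmod\fp$ for some $s\in\{1,\ldots,N\}^2$. Put
$$E_\theta(N)=\frac1{[F:\Q]}\sum_{\fp\in\mathcal S_\theta(N)}\log\Nm\fp.$$
Let $N$ be large, and suppose that $p>N$ divides $f(s_1)$ and $f(s_2)$, where $1\le s_1<s_2\le N$. Then $p\nmid f_d$ and $p$ is unramified in $F$. Modulo each $\fp\mid p$, the integers $s_1,s_2$ are congruent to two distinct roots of $f$. Hence $E_f(N)\le\sum_\theta E_\theta(N)$. It suffices to prove, for each $\theta$, that
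\begin{equation}\label{eq:theta}\sum_{i=1}^t\frac{E_\theta(N_i)}{N_i\log N_i}\le210\sqrt t.\end{equation}

\case{$\theta$ is not independent} Since $\alpha$ and $\beta$ are irrational, $\beta=b\alpha+c$ with $b,c\in\Q$ and $b\ne0$. By Galois conjugation the map $x\mapsto bx+c$ permutes the roots of $f$, so it has finite order. It is not the identity, so $b=-1$. Thus $\alpha+\beta=c$, and $f_dc\in\Z$.

Let $\fp\in\mathcal S_\theta(N)$ lie above $p$, with $\theta\equiv(s_1,s_2)\pmod\fp$. Then $p\mid f_d(s_1+s_2-c)$. If this integer is nonzero, then $p\ll_fN$. If it is zero, then $s_1\le c$, and $p\mid f(s_1)$ gives $p\ll_f1$. By Chebyshev's bound $E_\theta(N)\ll_fN$, and \eqref{eq:theta} follows.

\case{$\theta$ is independent} Take $G$ from Lemma \ref{lem:aux}. Then $\gamma=f_d^KG(\theta)$ is a nonzero algebraic integer in $F$. The Taylor expansion of $G$ at an integer point has integer coefficients. So (c) gives $v_\fp(\gamma)\ge k/N_i$ for every $\fp\in\mathcal S_\theta(N_i)$. Since $N_{i+1}\ge2N_i$, for every $\fp$ we have
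$$\sum_{i:\ \fp\in\mathcal S_\theta(N_i)}\frac k{N_i}\le2v_\fp(\gamma).$$
Multiply by $\log\Nm\fp$ and sum over $\fp$. By (b), for large $N_1$,
$$k\sum_{i=1}^t\frac{E_\theta(N_i)}{N_i}\le\frac{2\log|\Nm_{F/\Q}\gamma|}{[F:\Q]}\le2K\log|f_d|+4K\log N_t\le5K\log N_t.$$
Now $K\le21\sqrt t\,k$ and $\log N_t\le2\log N_i$, which gives \eqref{eq:theta}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:E}]
Let $\cE=\{N:E_f(N)>\epsilon N\log N\}$. Fix an integer $t\ge2$ with $t>(210d^2/\epsilon)^2$, and let $X$ be large. By Lemma \ref{lem:average}, the set $\cE\cap[X,X^{1+\eta_1}]$ contains no sequence $N_1,\ldots,N_t$ with $N_{i+1}\ge W_1N_i$. Choosing elements greedily, starting from the smallest, we see that this set is covered by $t-1$ intervals $[Y,W_1Y]$.

The range $[X,X^2]$ is covered by $\lceil1/\eta_1\rceil$ ranges $[X',X'^{1+\eta_1}]$ with $X'\ge X$. So $\cE\cap[X,X^2]$ is covered by
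$$(t-1)\lceil\log_2W_1\rceil\lceil1/\eta_1\rceil$$
dyadic intervals, a number depending only on $d$ and $\epsilon$. Enlarging the constant takes care of bounded $X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
Apply Proposition \ref{prop:E} with $\epsilon/(2d^2)$ in place of $\epsilon$. By \eqref{eq:redL} and \eqref{eq:upper}, the inequality \eqref{eq:main} holds for all large $N$ outside the resulting sparse set. A sparse set remains sparse after adding finitely many elements.
\end{proof}

\section{Proof of Theorems \ref{thm:l} and \ref{thm:all}}\label{sec:radical}

In view of \eqref{eq:redl}, it remains to bound $\Lambda_f(N)$ from below. We factor $n-\alpha$ in the field generated by a root $\alpha$ of $f$, as has been done for power-free values since Nair \cite{Nai76}. We then use Dirichlet's theorem to merge the large prime factors into a single ideal. This device is borrowed from the reduction of many logarithms to two by Bombieri and Cohen \cite{BC97} and Bilu and Bugeaud \cite{BB00}. In this section $n$ is again an argument of $f$, and implied constants depend on $f$.

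\begin{lem}\label{lem:radical}
Let $R\ge2$ be an integer and let $f$ be irreducible of degree $d\ge(10^4R)^R$. The number of integers $n\in[N^{9/10},N]$ with
\begin{equation}\label{eq:deficient}
\prod_{p\le N}p^{v_p(f(n))}\le N^R\qquad\text{and}\qquad\prod_{p>N,\ p\mid f(n)}p\le N^R
\end{equation}
is $O(N^{3/4}(\log N)^d)$.
\end{lem}

\begin{proof}
Put $Q=10^4R$ and $F=\Q(\alpha)$, where $f(\alpha)=0$. Let $N$ be large and let $n$ be as in the statement. If $p>N$ divides $f(n)$, then $p\nmid f_d\,\disc(f)$. So exactly one prime ideal of $F$ above $p$ divides $f_d(n-\alpha)$, and it has norm $p$. Thus
$$(f_d(n-\alpha))=\mathfrak a\prod_{j=1}^m\fp_j^{e_j},\qquad\Nm\mathfrak a\ll N^R,\qquad\Nm\fp_j=p_j>N,\qquad\prod_{j=1}^mp_j\le N^R.$$
In particular $m\le R-1$. Also
$$\tfrac d2\log N\le\sum_je_j\log p_j\le d\log N+O(1).$$
Order the primes so that $e_1$ is the largest exponent. Then $d/(2R)\le e_1\le d$, and there are $O(1)$ possible tuples $(e_1,\ldots,e_m)$.

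For each tuple, Dirichlet's theorem gives an integer $1\le q\le Q^{m-1}$ and integers $b_j\ge0$ such that, with $\xi=q/e_1$,
$$b_1=q,\qquad|b_j-\xi e_j|\le1/Q\quad(1\le j\le m).$$
Fix one such choice for each tuple. Then $\xi R\le2R^2Q^{R-2}/d\le2\cdot10^{-8}$. The ideal $\mathfrak b=\prod_j\fp_j^{b_j}$ satisfies
\begin{equation}\label{eq:b}\log\Nm\mathfrak b\le(\xi d+R/Q)\log N+O(1)\le\tfrac d{10}\log N.\end{equation}
Choose $\mathfrak c$ from a fixed set of ideal class representatives so that $\mathfrak b\mathfrak c=(y_n)$ is principal. By the unit theorem we may arrange that $\log|\iota y_n|=O(\log N)$ for every embedding $\iota:F\to\C$.

We sort the integers $n$ into classes according to the following data:
\begin{enumerate}
\item[(a)] the tuple $(e_j)$, the ideal $\mathfrak c$, and the signs of $y_n$ at the real places;
\item[(b)] the integer part of $n/N^{1/2}$;
\item[(c)] the cube, in a grid of side $N^{-1/(4d)}$ in $\mathbb R^d$, containing the vector formed by $\log|\iota y_n|$ at the infinite places and $\arg\iota y_n\in[0,2\pi)$ at the complex places.
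\end{enumerate}
There are $O(N^{3/4}(\log N)^d)$ classes. We show that no class has two elements.

Suppose that $n\ne n'$ are in the same class, and mark the objects attached to $n'$ with a prime. Put
$$x=\frac{y_n}{y_{n'}},\qquad u=\frac{n-\alpha}{n'-\alpha},\qquad\delta=\max_\iota|\iota x-1|.$$
Then $\delta\ll N^{-1/(4d)}$ and $|\iota u-1|\ll N^{-2/5}$ for all $\iota$. The ideal $\fp_1$ divides $\mathfrak b$. It does not divide $\mathfrak b'$, since $p_1\nmid n-n'$. As $(x)=\mathfrak b/\mathfrak b'$, we see that $(x-1)\mathfrak b'$ is a nonzero integral ideal. Taking norms and using \eqref{eq:b} gives $\delta\ge N^{-1/10}$. Let $l$ be the least positive integer with $\delta^l\le N^{-1/5}$. Then
\begin{equation}\label{eq:l}l\le d,\qquad N^{-3/10}\le\delta^l\le N^{-1/5}.\end{equation}

Among the integers $0\le a\le100d$ there are $d+1$ for which the fractional parts of $a\xi$ lie in one interval of length $1/100$. Subtracting the smallest, we obtain distinct integers $a_0,\ldots,a_l\in[0,100d]$ and integers $g_i\ge0$ with $|a_i\xi-g_i|\le1/100$. Consider
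$$\gamma=\sum_{i=0}^l\frac{x^{a_i}u^{-g_i}}{\prod_{i'\ne i}(a_i-a_{i'})}\in F.$$
With $1$ in place of $u$, this sum is the $l$-th divided difference of the function $a\mapsto x^a=\sum_r\binom ar(x-1)^r$. Hence, for every $\iota$,
$$\iota\gamma=\frac{(\iota x-1)^l}{l!}+O(\delta^{l+1}+N^{-2/5}).$$
By \eqref{eq:l} the error is $o(\delta^l)$. An embedding with $|\iota x-1|=\delta$ shows that $\gamma\ne0$, and the product over all embeddings gives
\begin{equation}\label{eq:gamma}0<|\Nm_{F/\Q}\gamma|\ll N^{-d/5}.\end{equation}

On the other hand,
$$(x^{a_i}u^{-g_i})=(\mathfrak a'/\mathfrak a)^{g_i}\prod_j(\fp_j/\fp_j')^{a_ib_j-g_ie_j},\qquad|a_ib_j-g_ie_j|\le\frac{100d}Q+\frac{e_j}{100},$$
and $g_i\le100d\xi+1$. So the terms of $\gamma$ have a common denominator ideal $\mathfrak d$ with
$$\log\Nm\mathfrak d\le(100d\xi+1)R\log N+2\left(\frac{100dR}Q+\frac d{100}\right)\log N+O(1)\le\frac d{10}\log N.$$
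Thus $|\Nm_{F/\Q}\gamma|\ge N^{-d/10}$, which contradicts \eqref{eq:gamma}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:l} and \ref{thm:all}]
We show that
\begin{equation}\label{eq:Lambda}\Lambda_f(N)\gtrsim c_dN\log N.\end{equation}
Each $n\le N$ contributes $O(\log N)$ to the second sum in \eqref{eq:small}. By Proposition \ref{prop:free}, that sum is therefore at most $k_d\Lambda_f(N)+o(N\log N)$. This gives \eqref{eq:Lambda} with the constant $(d-1)/k_d$.

Now suppose that $R=R_d\ge2$. By the first formula in \eqref{eq:small}, at most $(1/R+o(1))N$ integers $n\le N$ violate the first inequality in \eqref{eq:deficient}. By Lemma \ref{lem:radical}, at least $(1-1/R-o(1))N$ integers $n\le N$ must then violate the second. Each of these contributes more than $R\log N$ to $\Lambda_f(N)$. This gives the constant $R-1$ and proves \eqref{eq:Lambda}.

Theorem \ref{thm:l} follows from \eqref{eq:Lambda}, the first bound in \eqref{eq:redl}, and Proposition \ref{prop:E} with $\epsilon/(2d)$ in place of $\epsilon$. Theorem \ref{thm:all} follows from \eqref{eq:Lambda} and the second bound in \eqref{eq:redl}.
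\end{proof}

\begin{thebibliography}{Mum65}

\bibitem[BB00]{BB00} Y. Bilu and Y. Bugeaud, \emph{D\'emonstration du th\'eor\`eme de Baker--Feldman via les formes lin\'eaires en deux logarithmes}, J. Th\'eor. Nombres Bordeaux 12 (2000), 13--23.

\bibitem[BC97]{BC97} E. Bombieri and P. B. Cohen, \emph{Effective Diophantine approximation on $\mathbb G_m$, II}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 24 (1997), 205--225.

\bibitem[Bro11]{Bro11} T. D. Browning, \emph{Power-free values of polynomials}, Arch. Math. 96 (2011), 139--150.

\bibitem[Can90]{Can90} J. Canny, \emph{Generalised characteristic polynomials}, J. Symbolic Comput. 9 (1990), 241--250.

\bibitem[Cil11]{Cil11} J. Cilleruelo, \emph{The least common multiple of a quadratic sequence}, Compos. Math. 147 (2011), 1129--1150.

\bibitem[Ent24]{Ent24} A. Entin, \emph{Lower bounds on the least common multiple of a polynomial sequence and its radical}, arXiv:2401.05184.

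\bibitem[Fal91]{Fal91} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem[GCD26]{GCD26} \emph{A classical proof of Vojta's conjecture for blowups of abelian surfaces and Silverman's GCD conjecture for elliptic divisibility sequences}, preprint, arXiv:2612.27652.

\bibitem[Hoo67]{Hoo67} C. Hooley, \emph{On the power free values of polynomials}, Mathematika 14 (1967), 21--26.

\bibitem[MR21]{MR21} J. Maynard and Z. Rudnick, \emph{A lower bound on the least common multiple of polynomial sequences}, Riv. Mat. Univ. Parma 12 (2021), 143--150.

\bibitem[Mum65]{Mum65} D. Mumford, \emph{A remark on Mordell's conjecture}, Amer. J. Math. 87 (1965), 1007--1016.

\bibitem[Nai76]{Nai76} M. Nair, \emph{Power free values of polynomials}, Mathematika 23 (1976), 159--183.

\bibitem[OAI26]{OAI26} OpenAI, \emph{Squarefree values of quartics and power-free values of polynomials}, preprint, September 2026, \texttt{github.com/openai/math}.

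\bibitem[Phi86]{Phi86} P. Philippon, \emph{Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs}, Bull. Soc. Math. France 114 (1986), 355--383.

\bibitem[RZ21]{RZ21} Z. Rudnick and S. Zehavi, \emph{On Cilleruelo's conjecture for the least common multiple of polynomial sequences}, Rev. Mat. Iberoam. 37 (2021), 1441--1458.

\bibitem[Sah20]{Sah20} A. Sah, \emph{An improved bound on the least common multiple of polynomial sequences}, J. Th\'eor. Nombres Bordeaux 32 (2020), 891--899.

\bibitem[Tec24]{Tec24} M. Technau, \emph{Zero sums amongst roots and Cilleruelo's conjecture on the LCM of polynomial sequences}, arXiv:2401.05724.

\bibitem[Voj91]{Voj91} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991), 509--548.

\bibitem[Wal00]{Wal00} M. Waldschmidt, \emph{Diophantine Approximation on Linear Algebraic Groups}, Springer, 2000.

\end{thebibliography}

\end{document}
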